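\documentclass[reqno]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title[Periodic optimization in the $C^2$ topology]{Typicality of periodic optimization\\ in the $C^2$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectures of Yuan--Hunt and Hunt--Ott for $C^2$ performance functions. Over every Axiom~A diffeomorphism and every expanding map, in any dimension, the $C^2$ functions whose maximizing measure is unique, periodic and stable form an open, dense and prevalent set. The same holds in $C^r$ for $1\le r<r_0$, where $r_0>2$ depends on the map. For every larger finite $r$, the only other possibility for a prevalent function is a linearly recurrent minimal set with an infinite odometer factor.
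\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a compact connected smooth Riemannian manifold without boundary, let $T:M\to M$ be a $C^1$ map, and let $\Lambda\subset M$ be a non-empty compact set with $T(\Lambda)=\Lambda$. Write $\mathcal M$ for the set of $T$-invariant Borel probability measures on $\Lambda$. To a continuous \emph{performance function} $f:M\to\R$ one attaches the number
\[
\beta(f)=\max_{\nu\in\mathcal M}\int f\dif\nu ,
\]
and a measure attaining the maximum is called \emph{maximizing}. The \emph{typically periodic optimization} (TPO) problem asks whether, for chaotic $T$ and typical smooth $f$, the maximizing measure is carried by a periodic orbit. Hunt and Ott \cite{HO96L,HO96E} conjectured that this is so for almost every member of a typical family. Yuan and Hunt \cite{YH99} conjectured that it is so for a topologically generic smooth $f$, over every Axiom~A or uniformly expanding system. Both conjectures are discussed in the surveys \cite{Boc18,Jen19}.

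The topological conjecture is a theorem up to regularity $C^1$. Contreras \cite{Con16} proved it for Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ25} proved it for H\"older, Lipschitz and $C^1$ functions over both expanding and Axiom~A systems. For recent extensions to other dynamics and to rougher functions, see \cite{HHJL26,HJXZ26,JLS26}. The proofs in \cite{Con16,HLMXZ25} subtract from $f$ a small multiple of the distance to a well chosen periodic orbit. This perturbation can be smoothed with small $C^1$ norm. Its second derivative, however, grows as the points of the orbit come closer together, and the method stops there.

On the measure-theoretical side, Bousch \cite{Bou00} solved the problem for the translates of the cosine over the doubling map, and Morris \cite{Mor21} showed that uniqueness of the maximizing measure is prevalent. Over symbolic systems, prevalence of periodicity was obtained for very strong moduli of continuity in \cite{BZ16,DLZ24}, and recently for Lipschitz functions by Hao, Koval and Li \cite{HKL26}.

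The only general results we know of in the $C^r$ topology with $r\ge2$ are due to Gao, Shen and Zhang \cite{GSZ25}. They proved both conjectures, for all $r$, over real analytic expanding circle maps and over a residual set of $C^r$ expanding circle maps. Their proof uses analyticity and the order of the circle. It leaves the conjecture of Yuan and Hunt open for each $r\ge2$, even on the circle.

Here we settle both conjectures for $r=2$, with no restriction on the map or on the dimension. We call $(\Lambda,T)$ \emph{uniformly hyperbolic} if $\Lambda$ is locally maximal and either $T$ is a diffeomorphism and $\Lambda$ is a hyperbolic set, or $T$ is expanding on $\Lambda$. This includes every expanding map, with $\Lambda=M$. It also includes every Axiom~A diffeomorphism, with $\Lambda$ the non-wandering set, which carries all invariant measures. To each such system we attach an explicit number
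\[
r_0=r_0(\Lambda,T)>2,
\]
given in \eqref{eqn:r0}.

For real $r\ge1$, let $\C^r$ be the Banach space of $C^r$ functions on $M$, understood in the H\"older sense when $r$ is not an integer. For a periodic orbit $\mathcal O\subset\Lambda$, let $\mu_{\mathcal O}$ be its invariant probability measure. We say that $f$ is \emph{locked} if, for some $\mathcal O$, every function in a $C^1$ neighborhood of $f$ has $\mu_{\mathcal O}$ as its only maximizing measure. The locked functions in $\C^r$ form an open set $\C^r_\#$. A \emph{$C^r$ family with $k$ parameters} is a $C^r$ function $(\mathbf s,x)\mapsto f_{\mathbf s}(x)$ on $[0,1]^k\times M$.

\begin{thml}\label{thm:A}
Let $(\Lambda,T)$ be uniformly hyperbolic, let $1\le r<r_0$, and let $k\ge1$. For a residual set of $C^r$ families with $k$ parameters, $f_{\mathbf s}$ is locked for Lebesgue almost every $\mathbf s\in[0,1]^k$.
\end{thml}

This is the conjecture of Hunt and Ott for these systems, in the form given to it in \cite{GSZ25}. The next theorem is the conjecture of Yuan and Hunt.

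\begin{thml}\label{thm:B}
Let $(\Lambda,T)$ be uniformly hyperbolic and let $1\le r<r_0$. Then $\C^r_\#$ is open and dense in $\C^r$. In particular, over every Axiom~A diffeomorphism and every expanding map, an open and dense set of $C^2$ functions has a unique maximizing measure, carried by a periodic orbit.
\end{thml}

Both statements follow from a theorem about prevalence, in the sense of \cite{Chr73,HSY92}. A subset of a Banach space is \emph{shy} if it lies in a Borel set $S$ all of whose translates are null for one compactly supported Borel probability measure. Such a measure is said to be \emph{transverse} to $S$. The complement of a shy set is \emph{prevalent}. Our main result is the following.

\begin{thml}\label{thm:C}
Let $(\Lambda,T)$ be uniformly hyperbolic and let $1\le r<r_0$. Then $\C^r_\#$ is prevalent in $\C^r$.
\end{thml}

We do not prove the conjectures for $r\ge r_0$. In that range the proof still leaves only one very restricted alternative.

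\begin{thml}\label{thm:D}
Let $(\Lambda,T)$ be uniformly hyperbolic and let $1\le r<\infty$. There is $K>0$ such that a prevalent $f\in\C^r$ either is locked, or has a unique maximizing measure whose support $X$ is an infinite minimal set with the following properties.
\begin{enumerate}
\item[(i)] For all small $\delta$, every orbit segment in $X$ of length at least $K\log(1/\delta)$ is $\delta$-dense in $X$.
\item[(ii)] $T|X$ has an infinite odometer as a topological factor.
\end{enumerate}
\end{thml}

{\bf Outline of the proof.}
We first add to $f$ a random sum of bump functions at all scales. Almost surely the result is \emph{stiff} (Definition~\ref{defn:stiff}). Roughly, this means that all invariant measures within $\delta^{r+\eps}$ of the optimum give nearly the same mass to each set of size $\delta$.

Let $X$ be the support of the maximizing measure of a stiff function. Cut $X$ into its clusters at scale $e^{-t}$, and record the transitions between clusters in a graph $G_t$. If $\kappa>r$, the cycles of $G_{\kappa t}$ are shadowed by nearly optimal periodic orbits. It follows that all of them pass over each edge of $G_t$ with exactly the same frequency. We call such a set $X$ \emph{$\kappa$-balanced}.

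The rest of the argument is combinatorial. Suppose that $X$ is infinite, and let $q(t)$ be the greatest common divisor of the cycle lengths of $G_t$. Balance gives $q(\kappa t)\ge2q(t)$. It also makes every path of length $q(t)$ in $G_{\kappa t}$ essentially determined by its endpoints, and with hyperbolicity this yields $q(t)=O(t)$. Hence $\kappa\ge2$, which already proves the theorems for $r<2$.

At $r=2$ the two estimates meet. In the borderline case, $X$ would be assembled over many consecutive scales from two blocks by the Thue--Morse rule $A\mapsto AB$, $B\mapsto BA$. This rule never lengthens the stretches on which the two blocks agree, whereas the geometry requires these stretches to grow. This gives $\kappa\ge r_0>2$.

Several ingredients come from earlier work. Random perturbations at all scales were used in \cite{BZ16,DLZ24}, and the convexity of $\beta$ in \cite{Mor21}. Zero entropy is obtained, as in \cite{Mor08}, from the closing lemma of \cite{BQ07}. The principle that nearly optimal orbits share their word frequencies is central to \cite{HKL26}, where it is used to bound periods and is combined with the orbit-halving argument of \cite{HLMXZ25}. The doubling of $q(t)$ is a counterpart of that halving. What is new here is the linear bound on $q(t)$ and the analysis of the borderline case.

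\medskip
In \S\ref{sec:pre} we collect the tools and derive Theorems~\ref{thm:A} and~\ref{thm:B} from Theorem~\ref{thm:C}. In \S\ref{sec:stiff} we show that stiff functions have balanced maximizing sets, and in \S\ref{sec:shy} that stiffness is prevalent. The combinatorial argument is in \S\ref{sec:period}, which ends with the proofs of Theorems~\ref{thm:C} and~\ref{thm:D}.

\section{Preliminaries}\label{sec:pre}

From now on $(\Lambda,T)$ is a fixed uniformly hyperbolic system and $D=\dim M$. The lemmas of this section are known. Their proofs are short, so we include them.

\subsection{Hyperbolicity}
A \emph{closed $\delta$-pseudo-orbit of period $n$} is a sequence $(x_j)_{j\in\Z/n\Z}$ in $\Lambda$ with $\dist(Tx_j,x_{j+1})\le\delta$ for all $j$. There are constants $\delta_0>0$, $C_0\ge1$ and $0<\lambda\le L$ such that the following hold for points of $\Lambda$.
\begin{itemize}
\item[(H1)] $\dist(Tx,Ty)\le e^L\dist(x,y)$.
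\item[(H2)] If $\dist(T^jx,T^jy)\le\delta_0$ for $0\le j\le2n$, then $\dist(T^nx,T^ny)\le C_0e^{-\lambda n}$.
\item[(H3)] For each closed $\delta_0$-pseudo-orbit $(x_j)$ of period $n$ there is $p\in\Lambda$ with $T^np=p$ and
\[
\sum_{j=0}^{n-1}\dist(T^jp,x_j)\le C_0\sum_{j=0}^{n-1}\dist(Tx_j,x_{j+1}).
\]
\end{itemize}
The first two are standard. The third is Anosov's closing lemma with sums in place of maxima. It holds because an error made at time $i$ displaces the shadowing orbit at time $j$ by an amount that decays exponentially in $|i-j|$; see \cite{ST24}. We use no other property of $T$. Put
\begin{equation}\label{eqn:r0}
N=13+\lceil\log_2(L/\lambda)\rceil,\qquad r_0=2\cdot(3/2)^{1/N}\in(2,3).
\end{equation}

The following lemma is due to Bressaud and Quas \cite{BQ07}.

\begin{lem}\label{lem:BQ}
Let $X\subset\Lambda$ be non-empty and compact with $T(X)=X$. As $s\to\infty$, the set $X$ contains closed $e^{-s}$-pseudo-orbits of period $e^{o(s)}$.
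\end{lem}

\begin{proof}
Partition $X$ into finitely many sets of diameter at most $\delta_0$, and let $W_n$ be the set of itineraries of length $n$. By submultiplicativity there is $h\ge0$ with $e^{hn}\le\#W_n\le e^{hn+o(n)}$.

Form a directed graph on $W_n$, with an edge from $a$ to $b$ when $ab\in W_{2n}$. Let $\ell+1$ be the length of its shortest cycle. Any $\ell$ vertices span an acyclic subgraph. So a path with $\ell$ vertices has no repetitions and is determined by its set of vertices. If $\ell\ge1$, it follows that
\[
e^{hn\ell}\le\#W_{n\ell}\le\binom{\#W_n}{\ell}\le\Big(\frac{e\,\#W_n}{\ell}\Big)^{\ell}.
\]
Thus $\ell\le e^{o(n)}$.

Take $n=2m+1$ and a shortest cycle $(a_i)$, and choose $z_i\in X$ with itinerary $a_ia_{i+1}$. By (H2), $\dist(T^{n+m}z_i,T^mz_{i+1})\le C_0e^{-\lambda m}$. The segments $T^mz_i,\dots,T^{n+m-1}z_i$ therefore join into a closed $C_0e^{-\lambda m}$-pseudo-orbit of period $n(\ell+1)$.
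\end{proof}

\subsection{Sub-actions}
The next statement is Ma\~n\'e's lemma without loss of regularity; see \cite{Bou11,ST24}.

\begin{lem}\label{lem:sub}
For each Lipschitz $f$ there is a Lipschitz $u:\Lambda\to\R$ such that $f+u\le u\circ T+\beta(f)$ on $\Lambda$.
\end{lem}

\begin{proof}
Assume $\beta(f)=0$. For a finite sequence $x_0,\dots,x_n$ in $\Lambda$, write
\[
S=\sum_{j<n}f(x_j),\qquad \Sigma=\sum_{j<n}\dist(Tx_j,x_{j+1}).
\]
It is enough to find $A>0$ such that $S-A\Sigma$ is bounded above over all sequences. Indeed, $u(x)=\sup\{S-A\Sigma:n\ge1,\ x_n=x\}$ is then $A$-Lipschitz and satisfies $u(Tx)\ge u(x)+f(x)$.

By (H3), $S\le C_0\Lip(f)\Sigma$ for closed $\delta_0$-pseudo-orbits. Partition $\Lambda$ into $k$ sets of diameter at most $\delta_0/2$, and consider a sequence whose errors are all at most $\delta_0/2$. Let $x_j$ be its last point in the set containing $x_0$. If $j>0$, then $x_0,\dots,x_{j-1}$ closes up with an additional error of at most $\delta_0/2$. Remove $x_0,\dots,x_j$ and repeat. This ends after at most $k$ rounds, so $S\le C_0\Lip(f)\Sigma+B$ with $B$ independent of the sequence.

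A general sequence has at most $2\Sigma/\delta_0$ errors larger than $\delta_0/2$. Cutting it at these errors shows that $A=C_0\Lip(f)+2(B+\|f\|_{C^0})/\delta_0$ works.
\end{proof}

We call $\beta(f)-\int f\dif\nu$ the \emph{deficit} of $\nu\in\mathcal M$.

\begin{lem}\label{lem:cheap}
Let $f$ be Lipschitz and let $X$ be the support of a maximizing measure. Then every invariant measure on $X$ is maximizing. Moreover, there is $A_f$ with the following property. If $(x_j)$ is a closed $\delta$-pseudo-orbit in $X$ with $\delta\le\delta_0$, and $p$ is given by {\rm(H3)}, then the invariant measure on the orbit of $p$ has deficit at most $A_f\delta$.
\end{lem}

\begin{proof}
The continuous function $u\circ T+\beta(f)-f-u$ is non-negative and has integral zero for a maximizing measure. So it vanishes on $X$, which proves the first claim. For a pseudo-orbit of period $n$ in $X$ we get
\[
\sum_j\big(\beta(f)-f(x_j)\big)=\sum_j\big(u(x_{j+1})-u(Tx_j)\big)\le n\Lip(u)\delta .
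\]
By (H3), we may take $A_f=\Lip(u)+C_0\Lip(f)$.
\end{proof}

\subsection{Shyness and prevalence}\label{sse:shy}
We use three facts about shy sets; see \cite{HSY92}.
\begin{itemize}
\item A countable union of shy sets is shy.
\item A transverse measure can be chosen with support in any given ball about the origin. In particular, prevalent sets are dense.
\item A Borel set is shy if all its translates are null for a Borel probability measure carried by a closed separable subspace. Indeed, such a measure gives positive mass to a compact set, and we may restrict it to that set.
\end{itemize}

\subsection{Locking}
The next proposition corresponds to \cite[Theorem~2.4]{GSZ25}. Estimates like \eqref{eqn:lock} go back to \cite{YH99,BZ16}.

\begin{prop}\label{prop:lock}
For each $r\ge1$, the functions in $\C^r\setminus\C^r_\#$ that have a periodic maximizing measure form a shy set.
\end{prop}

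\begin{proof}
Fix a periodic orbit $\mathcal O$. Let $U$ be an open neighborhood of $\mathcal O$ so small that every orbit segment in $U$ stays $\delta_0$-close to the orbit of a single point of $\mathcal O$.

Let $h$ be Lipschitz. By (H2), the sum of $h-\int h\dif\mu_{\mathcal O}$ along such a segment is $O(\Lip(h))$, whatever the length of the segment. Each term outside $U$ is also $O(\Lip(h))$. The ergodic theorem now gives a constant $C_{\mathcal O}$ with
\begin{equation}\label{eqn:lock}
\Big|\int h\dif\nu-\int h\dif\mu_{\mathcal O}\Big|\le C_{\mathcal O}\Lip(h)\,\nu(\Lambda\setminus U)\qquad\text{for all }\nu\in\mathcal M.
\end{equation}
In particular, $\nu(\Lambda\setminus U)>0$ unless $\nu=\mu_{\mathcal O}$.

Choose a $C^\infty$ function $\varphi\le0$ that vanishes on $\mathcal O$ and is at most $-1$ outside $U$. Suppose that $\mu_{\mathcal O}$ maximizes $f$. For $s>0$ and $g=f+s\varphi+h$, we have
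\[
\int g\dif\nu-\int g\dif\mu_{\mathcal O}\le-\big(s-C_{\mathcal O}\Lip(h)\big)\,\nu(\Lambda\setminus U).
\]
Hence $f+s\varphi$ is locked for every $s>0$. So the closed set of non-locked functions maximized by $\mu_{\mathcal O}$ meets each line parallel to $\varphi$ at most once, and it is shy. By (H2) there are only countably many periodic orbits.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}
We assume Theorem~\ref{thm:C} and argue as in \cite{GSZ25}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The set $\C^r_\#$ is open by definition. It is prevalent, hence dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal F_n$ be the set of families for which the locked parameters have measure greater than $1-1/n$. If a family is locked on a compact set of parameters, then so is every nearby family. Hence $\mathcal F_n$ is open.

Take any family $(f_{\mathbf s})$, and a measure transverse to $\C^r\setminus\C^r_\#$ with support in a small ball about the origin. By Fubini's theorem, for almost every $\omega$ the function $f_{\mathbf s}+\omega$ is locked for almost every $\mathbf s$. So each $\mathcal F_n$ is dense, and $\bigcap_n\mathcal F_n$ is the required residual set.
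\end{proof}

\section{Stiff functions and balanced sets}\label{sec:stiff}

For each large integer $t$, fix a $C^\infty$ partition of unity $(\psi_{t,i})_{i\in I_t}$ on $M$, with $\psi_{t,i}\ge0$, such that:
\begin{itemize}
\item each support has diameter at most $e^{-t}$, and $\#I_t=O(e^{Dt})$;
\item a set of diameter at most $3e^{-t}$ meets a bounded number of supports;
\item $\|\sum_ic_i\psi_{t,i}\|_{C^r}=O(e^{rt}\max_i|c_i|)$ for each fixed $r$.
\end{itemize}
Normalized bump functions centered on a maximal $\frac14e^{-t}$-separated set have these properties.

\begin{defn}\label{defn:stiff}
A function $f$ is \emph{$r$-stiff} if, for every rational $\eps>0$, the following holds for all large integers $t$. Whenever $\nu,\nu'\in\mathcal M$ have deficit at most $e^{-(r+3\eps)t}$,
\[
\Big|\int\psi_{t,i}\dif\nu-\int\psi_{t,i}\dif\nu'\Big|<e^{-\eps t}\qquad\text{for all }i\in I_t .
\]
\end{defn}

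Let $X\subset\Lambda$ be a minimal set and let $t>0$ be real. The \emph{$t$-cells} of $X$ are the classes of the equivalence relation on $X$ generated by $\dist(x,y)\le e^{-t}$. They form a finite partition of $X$ into relatively open and closed sets, at mutual distance greater than $e^{-t}$.

Let $G_t$ be the directed graph whose vertices are the $t$-cells, with one edge from $P$ to $Q$ whenever $P\cap T^{-1}Q\neq\emptyset$. We identify that edge with the set $P\cap T^{-1}Q$. Thus the edges also partition $X$. By minimality, $G_t$ is strongly connected. For $t'\ge t$, each $t'$-cell lies in a $t$-cell, so paths in $G_{t'}$ \emph{project} to paths in $G_t$. A \emph{cycle} is a closed path $\gamma$, its length is $|\gamma|$, and it is \emph{simple} if it repeats no vertex.

\begin{lem}\label{lem:cells}
Suppose that $T|X$ has topological entropy zero. Then $X$ is covered by $e^{o(t)}$ sets of diameter at most $e^{-t}$. There are $e^{o(t)}$ $t$-cells, each of diameter at most $e^{-t+o(t)}$.
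\end{lem}

\begin{proof}
Cover $X$ by $e^{o(n)}$ Bowen balls of length $2n+1$ and radius $\delta_0/2$. Their images under $T^n$ cover $X$, and by (H2) they have diameter at most $C_0e^{-\lambda n}$. This gives the first claim.

Each set of the cover lies in one $t$-cell. A chain with steps at most $e^{-t}$ can be shortened so that it has at most two points in each set of the cover. The other claims follow.
\end{proof}

\begin{defn}\label{defn:bal}
Let $\kappa>1$. A minimal set $X$ with an invariant probability measure $\mu$ is \emph{$\kappa$-balanced} if $T|X$ has topological entropy zero and the following holds for all large $t$. For each cycle $\gamma$ in $G_{\kappa t}$, the projection of $\gamma$ passes through each edge $E$ of $G_t$ exactly $\mu(E)|\gamma|$ times.
\end{defn}

\begin{prop}\label{prop:bal}
Let $r\ge1$ and let $f\in\C^r$ be $r$-stiff. Then $f$ has a unique maximizing measure $\mu$. Its support $X$ is minimal, and it is $\kappa$-balanced for every $\kappa>r$.
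\end{prop}

\begin{proof}
\emph{Uniqueness.} Apply Definition~\ref{defn:stiff} with $\eps=D+1$ to two maximizing measures. Their integrals of $\sum_ic_i\psi_{t,i}$ differ by $O(e^{-t}\max_i|c_i|)$. Such sums approximate every continuous function, so the two measures agree. By Lemma~\ref{lem:cheap}, $\mu$ is then the only invariant measure on $X$. As $\mu$ has full support in $X$, the set $X$ is minimal.

\emph{Entropy.} Keep $\eps=D+1$. By Lemmas~\ref{lem:BQ} and~\ref{lem:cheap}, there is a periodic orbit of period $e^{o(t)}$ whose measure has deficit at most $e^{-(r+3\eps)t}$. If $\psi_{t,i}$ vanishes on this orbit, then $\int\psi_{t,i}\dif\mu<e^{-(D+1)t}$. Only $e^{o(t)}$ of the $\psi_{t,i}$ do not vanish on it. Hence $e^{o(t)}$ sets of diameter at most $e^{-t}$ cover $\mu$-measure $1-O(e^{-t})$.

Suppose that the ergodic measure $\mu$ has entropy $h>0$. By the Brin--Katok theorem \cite{BK83}, there are $\eta>0$ and a set $Y$ with $\mu(Y)>1/2$ such that, for all large $n$, every Bowen ball of length $n$ and radius $\eta$ centered in $Y$ has measure at most $e^{-hn/2}$. By (H1), a subset of $\Lambda$ of diameter at most $e^{-t}$ that meets $Y$ lies in such a ball with $n=\lfloor t/(2L)\rfloor$. So the above cover meets $Y$ in exponentially small measure, a contradiction. Thus $h=0$. By the variational principle $T|X$ has topological entropy zero, and Lemma~\ref{lem:cells} applies.

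\emph{Balance.} Fix $\kappa>r$ and a rational $\eps>0$ with $r+3\eps<\kappa$. Let $t$ be large and put $t'=\lceil t+L\rceil+2$. By (H1), distinct edges of $G_t$ are at distance greater than $e^{-t-L}>3e^{-t'}$.

For an edge $E$ of $G_t$, let $\psi_E$ be the sum of those $\psi_{t',i}$ whose support meets the $e^{-t'}$-neighborhood of $E$. Then $\psi_E$ equals $1$ on that neighborhood, and it vanishes on the $e^{-t'}$-neighborhood of every other edge. By Lemma~\ref{lem:cells}, the sum has $e^{o(t)}$ terms.

Let $\gamma$ be a simple cycle in $G_{\kappa t}$, so that $|\gamma|\le e^{o(t)}$. Choose a point $x_j$ in its $j$-th edge. Then $Tx_j$ and $x_{j+1}$ lie in the same $\kappa t$-cell, so $(x_j)$ is a closed $\delta$-pseudo-orbit with $\delta\le e^{-\kappa t+o(t)}$. Let $p$ be given by (H3) and let $\nu_\gamma$ be the invariant measure on its orbit. We have
\[
\dist(T^jp,x_j)\le C_0|\gamma|\delta<e^{-t'} .
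\]
Therefore $\int\psi_E\dif\nu_\gamma$ is exactly the proportion of the edges of $\gamma$ that project to $E$.

By Lemma~\ref{lem:cheap}, $\nu_\gamma$ has deficit at most $e^{-(r+3\eps)t'}$. By stiffness, the proportions for two simple cycles differ by at most $e^{-\eps t+o(t)}$. They are fractions with denominators $e^{o(t)}$, so they are equal.

Every cycle decomposes into simple cycles and therefore has the same proportion. Finally, the $\mu$-measures of the edges of $G_{\kappa t}$ form a non-negative flow of total mass one, conserved at each vertex. Such a flow is a convex combination of the uniform distributions on simple cycles. Hence the common proportion is $\mu(E)$.
\end{proof}

\section{Shyness of non-stiffness}\label{sec:shy}

This section uses only that $\mathcal M$ is a compact set of probability measures.

\begin{thm}\label{thm:shy}
For each $r\ge1$, the functions in $\C^r$ that are not $r$-stiff form a shy set.
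\end{thm}

\begin{proof}
For fixed $\eps$, $t$ and $i$, the functions that violate the inequality of Definition~\ref{defn:stiff} form a closed set, by compactness of $\mathcal M$. So the set in question is Borel.

Let $\xi_{t,i}$ be independent real random variables with density $\frac12e^{-|\xi|}$, and put
\[
\omega=\sum_ta_t\sum_{i\in I_t}\xi_{t,i}\psi_{t,i},\qquad a_t=t^{-3}e^{-rt}.
\]
By the Borel--Cantelli lemma, almost surely $\max_i|\xi_{t,i}|\le(D+1)t$ for all large $t$. So the series converges absolutely in $\C^r$, and its law is carried by a closed separable subspace. By \S\ref{sse:shy}, it suffices to show that $f+\omega$ is almost surely $r$-stiff, for each fixed $f\in\C^r$.

Fix a rational $\eps>0$ and a large integer $t$, and write
\[
\eta=e^{-(r+3\eps)t},\qquad \Delta=e^{-\eps t},\qquad h=\frac{4\eta}{a_t\Delta}=4t^3e^{-2\eps t}\le1 .
\]
Let $B_i$ be the event that two measures of deficit at most $\eta$ for $f+\omega$ give $\psi_{t,i}$ integrals that differ by at least $\Delta$.

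Freeze all the variables except $\xi=\xi_{t,i}$. Then $b(\xi)=\beta(f+\omega)$ is a convex function of $\xi$. Let $m_i(\xi)$ be its right derivative divided by $a_t$. This function is non-decreasing and takes values in $[0,1]$. If $\nu$ has deficit at most $\eta$ at the parameter $\xi$, then
\[
b(\xi\pm h)\ge b(\xi)-\eta\pm a_th\int\psi_{t,i}\dif\nu .
\]
By convexity,
\begin{equation}\label{eqn:sandwich}
m_i(\xi-h)-\frac{\eta}{a_th}\le\int\psi_{t,i}\dif\nu\le m_i(\xi+h)+\frac{\eta}{a_th}.
\end{equation}
Since $\eta/(a_th)=\Delta/4$, on $B_i$ we have $m_i(\xi+h)-m_i(\xi-h)\ge\Delta/2$.

A translation by $h$ changes the density of $\xi$ by a factor between $e^{-h}$ and $e^h$. Integrating over all the variables, we get
\[
\mathbb E\big[m_i(\xi+h)-m_i(\xi-h)\big]\le(e^h-e^{-h})\,\mathbb E\,m_i(\xi)\le3h\,\mathbb E\,m_i(\xi).
\]
Markov's inequality gives $\mathbb P(B_i)\le(6h/\Delta)\,\mathbb E\,m_i(\xi)$.

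Almost surely $m_i$ is continuous at $\xi_{t,i}$. In that case the derivation of \eqref{eqn:sandwich}, with $\eta=0$ and $h\to0$, shows that $m_i(\xi_{t,i})=\int\psi_{t,i}\dif\mu$ for every maximizing measure $\mu$ of $f+\omega$. The $\psi_{t,i}$ sum to one, so $\sum_im_i(\xi_{t,i})=1$ almost surely. Consequently
\[
\mathbb P\Big(\bigcup_{i\in I_t}B_i\Big)\le\frac{6h}{\Delta}=24\,t^3e^{-\eps t}.
\]
This is summable in $t$. The Borel--Cantelli lemma, applied for each rational $\eps$, finishes the proof.
\end{proof}

\section{Periods of balanced sets}\label{sec:period}

Throughout \S\ref{sse:double}--\S\ref{sse:border}, $X$ is an \emph{infinite} $\kappa$-balanced set with measure $\mu$. We take $t$ large enough that Definition~\ref{defn:bal} applies and that the $t$-cells have diameter at most $\delta_0$. By minimality, $\mu$ is positive on non-empty relatively open subsets of $X$.

We shall use the following consequence of (H2) several times:
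\begin{equation}\label{eqn:aper}
\text{the itineraries through the $t$-cells have no common period.}
\end{equation}
Indeed, suppose that $n$ is such a period. Each $y\in X$ equals $T^mx$ for some $x\in X$, for any $m$. Applying (H2) to $x$ and $T^nx$ gives $\dist(y,T^ny)\le C_0e^{-\lambda m}$. So $y$ is periodic, which is impossible in an infinite minimal set.

\subsection{Doubling}\label{sse:double}
Let $q(t)$ be the greatest common divisor of the lengths of the cycles in $G_t$. Cycles project to cycles, so $q(t)$ divides $q(t')$ for $t\le t'$.

Since $G_t$ is strongly connected, there is a map $\pi_t:X\to\Z/q(t)\Z$, constant on $t$-cells, with $\pi_t\circ T=\pi_t+1$. We call it the \emph{phase} and normalize it to vanish at a fixed point of reference in $X$. By minimality, $\pi_{t'}$ reduces to $\pi_t$ modulo $q(t)$. Each \emph{phase class} $\pi_t^{-1}(i)$ has measure $1/q(t)$, and $T$ maps it onto the next one. Every vertex and every edge of $G_t$ lies in a single phase class.

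\begin{lem}\label{lem:basic}
The following hold for all large $t$.
\begin{enumerate}
\item[(i)] The measure of each edge and each vertex of $G_t$ is a positive multiple of $1/q(\kappa t)$.
\item[(ii)] Some vertex of $G_t$ has at least two outgoing edges, and $q(\kappa t)\ge2q(t)$.
\item[(iii)] Two paths in $G_{\kappa t}$ with the same endpoints and the same length $\ell\le q(t)$ have the same projection to $G_t$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For an edge $E$, the number $\mu(E)|\gamma|$ is an integer for every cycle $\gamma$ in $G_{\kappa t}$. Hence so is $\mu(E)q(\kappa t)$. A vertex is the disjoint union of its outgoing edges.

(ii) If each vertex had one outgoing edge, $G_t$ would be a single cycle, contrary to \eqref{eqn:aper}. Of two edges leaving the same vertex, one has measure at most $1/(2q(t))$. Now apply (i).

(iii) Complete both paths to cycles by one and the same return path. By balance, the two projections pass through each edge of $G_t$ equally often. They start at the same phase and use each phase at most once. Since an edge determines its phase, they coincide.
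\end{proof}

\subsection{The linear bound}
Part (iii) of the lemma limits the number of orbit segments of length $q(t)$. By (H2), these segments resolve $X$ down to a scale that is exponentially small in $q(t)$. This gives an inequality in which $q$ is composed with itself.

\begin{lem}\label{lem:comp}
For all large $t$,
\[
q\big(\tfrac{\lambda}{3}\,q(t)\big)\le\frac{q(\kappa^2t)^2}{q(\kappa t)} .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic}(i), each $\kappa t$-cell has measure at least $1/q(\kappa^2t)$. So there are at most $q(\kappa^2t)$ of them, and at most $q(\kappa^2t)/q(\kappa t)$ of any given phase.

Classify the points $x\in X$ by the $\kappa t$-cells of $x$ and of $T^{q(t)}x$. The first cell determines the phase of the second. Hence there are at most $q(\kappa^2t)^2/q(\kappa t)$ classes.

Let $x$ and $y$ be in the same class. By Lemma~\ref{lem:basic}(iii), $T^jx$ and $T^jy$ lie in the same $t$-cell for $0\le j\le q(t)$. Put $n=\lfloor q(t)/2\rfloor$ and $s=\lambda q(t)/3$. Since $q(t)\to\infty$ by Lemma~\ref{lem:basic}(ii), (H2) gives
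\[
\dist(T^nx,T^ny)\le C_0e^{-\lambda n}\le e^{-s}.
\]
So $T^n$ maps each class into a single $s$-cell. As $T^n(X)=X$, the number of $s$-cells is at most the number of classes. On the other hand, there is at least one $s$-cell of each of the $q(s)$ phases.
\end{proof}

For large integers $j$, write
\[
t_j=\kappa^j,\qquad q_j=q(t_j),\qquad \rho_j=q_{j+1}/q_j .
\]
By Lemma~\ref{lem:basic}(ii), $\rho_j$ is an integer and $\rho_j\ge2$.

\begin{prop}\label{prop:linear}
Let $m\ge4$ be an integer with $2^{m-2}\ge\kappa$. Then, for all large $j$,
\[
q_j<\frac{3\kappa^{m+1}}{\lambda}\,t_j .
\]
In particular, $\kappa\ge2$.
\end{prop}

\begin{proof}
Put $y_j=q_j/t_j$ and $Y=3\kappa^m/\lambda$, so that $y_{j+1}=y_j\rho_j/\kappa$.

Suppose that $y_j\ge Y$. Then $\lambda q_j/3\ge t_{j+m}$, and Lemma~\ref{lem:comp} gives $q_{j+m}\le q_{j+2}\,\rho_{j+1}$. That is,
\[
\rho_{j+2}\,\rho_{j+3}\cdots\rho_{j+m-1}\le\rho_{j+1}.
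\]
There are $m-2\ge2$ factors on the left, each at least $2$. Therefore
\begin{equation}\label{eqn:large}
y_j\ge Y\quad\Longrightarrow\quad\rho_{j+1}\ge\kappa\ \text{ and }\ \rho_{j+2}\le\tfrac12\rho_{j+1}.
\end{equation}

Now suppose that $y_j\ge\kappa Y$ for some large $j$. Then $y_j\ge Y$ and $y_{j+1}\ge Y$. Whenever $y_i\ge Y$ and $y_{i+1}\ge Y$, \eqref{eqn:large} gives $y_{i+2}\ge y_{i+1}\ge Y$. By induction, $y_i\ge Y$ for all $i\ge j$. By \eqref{eqn:large} again, $\rho_i\to0$, which is absurd. Hence $y_j<\kappa Y$ for all large $j$.

Finally, $q_j$ is at least a constant times $2^j$ and at most a constant times $\kappa^j$. So $\kappa\ge2$.
\end{proof}

\subsection{The borderline case}\label{sse:border}
We now show that $\rho_j$ cannot equal $2$ many times in a row. Fix a large index $j_0$, and call the $t_{j_0}$-cell containing a point its \emph{letter}. For $j>j_0$, call $i\in\Z/q_j\Z$ a \emph{hole} if the letter is not constant on the phase class $\pi_{t_j}^{-1}(i)$. Holes exist by \eqref{eqn:aper}. Let $g_j$ be the largest number of consecutive residues modulo $q_j$ none of which is a hole. Thus
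\begin{equation}\label{eqn:gq}
g_j<q_j .
\end{equation}

\begin{lem}\label{lem:holes}
The following hold for all large $j$.
\begin{enumerate}
\item[(i)] If $\rho_j=2$, then $g_j\ge t_j/(2L)$.
\item[(ii)] If $\rho_{j-1}=\rho_j=2$, then $g_{j+1}=g_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $\rho_j=2$. By Lemma~\ref{lem:basic}(i), each vertex and each edge of $G_{t_j}$ has measure $1/q_j$ or $1/(2q_j)$. So a phase class consists either of one vertex, or of two vertices of measure $1/(2q_j)$. In the second case, each of the two vertices has exactly one incoming and one outgoing edge. By Lemma~\ref{lem:basic}(ii), the first case occurs. Let $P$ be a vertex that is a whole phase class.

(i) By Lemma~\ref{lem:cells}, $P$ has diameter at most $e^{-t_j+o(t_j)}$. By (H1), for $0\le i\le t_j/(2L)$ the phase class $T^i(P)$ has diameter less than $e^{-t_{j_0}}$. It therefore has a single letter. This proves (i).

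(ii) The phases with a single vertex cut the $q_j$ steps from $P$ back to $P$ into segments. By the description above, each segment is either one edge or a pair of parallel paths with common endpoints. In the latter case we call the two paths \emph{strands}. Each edge of a strand has measure $1/(2q_j)$.

By Lemma~\ref{lem:basic}(iii), the two strands of a segment of length at most $q_{j-1}$ have the same projection to $G_{t_{j-1}}$, so they spell the same letters. The lengths of the segments add up to $q_j=2q_{j-1}$. Hence at most one segment is longer than $q_{j-1}$.

For $x\in P$, consider the word formed by the letters of $x,Tx,\dots,T^{q_j-1}x$. By \eqref{eqn:aper}, this word is not the same for all $x\in P$. So there is exactly one long segment, and the word takes exactly two values $A$ and $B$, according to the strand that $x$ follows there. This splits $P$ into two open and closed sets $P_A$ and $P_B$, each of measure $1/(2q_j)$. The holes modulo $q_j$ are the positions where $A$ and $B$ differ.

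Since $q_{j+1}=2q_j$, the set $P$ is also the union of two phase classes $P_0$ and $P_1$ of $\pi_{t_{j+1}}$. Each has measure $1/(2q_j)$, and $T^{q_j}$ exchanges them.

Suppose that one of the two lifts of a hole to $\Z/q_{j+1}\Z$ is not a hole. The letter at a hole distinguishes $A$ from $B$, so the word is constant on $P_0$ or on $P_1$. After renaming, $P_0\subset P_A$. Both sets are open and closed and have the same measure, so $P_0=P_A$ and $P_1=P_B$. Then $A$ and $B$ alternate along every orbit, contrary to \eqref{eqn:aper}.

Thus both lifts of each hole are holes. A lift of a non-hole is clearly not a hole. It follows that $g_{j+1}=g_j$.
\end{proof}

\begin{thm}\label{thm:ratio}
If $\Lambda$ contains an infinite $\kappa$-balanced set, then $\kappa\ge r_0$.
\end{thm}

\begin{proof}
Since $r_0<3$, we may assume $\kappa\le3$. Proposition~\ref{prop:linear} with $m=4$ gives $\kappa\ge2$ and $q_j<729\,t_j/\lambda$ for large $j$.

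Suppose that $\rho_i=\rho_{i+1}=\dots=\rho_{i+n}=2$, with $i$ large and $n\ge1$. By Lemma~\ref{lem:holes} and \eqref{eqn:gq},
\[
\frac{t_{i+n}}{2L}\le g_{i+n}=g_{i+1}<q_{i+1}<\frac{729\,t_{i+1}}{\lambda}.
\]
Hence $2^{n-1}\le\kappa^{n-1}<2^{11}L/\lambda$. With $N$ as in \eqref{eqn:r0}, this means $n<N-1$.

So among any $N$ consecutive ratios $\rho_j$ with large indices, at least one is $3$ or more. Therefore
\[
q_{j+N}\ge3\cdot2^{N-1}q_j=r_0^N\,q_j
\]
for all large $j$. Since $q_j=O(\kappa^j)$, we conclude that $\kappa\ge r_0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:C} and \ref{thm:D}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $\kappa$ with $r<\kappa<r_0$, and let $f\in\C^r$ be $r$-stiff. By Proposition~\ref{prop:bal}, the support of its maximizing measure is a $\kappa$-balanced minimal set. By Theorem~\ref{thm:ratio} this set is finite, so it is a periodic orbit.

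Thus a function in $\C^r\setminus\C^r_\#$ either is not $r$-stiff or has a periodic maximizing measure. By Theorem~\ref{thm:shy} and Proposition~\ref{prop:lock}, $\C^r\setminus\C^r_\#$ lies in the union of two shy sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Put $\kappa=r+1$. Outside the same two shy sets, $f$ is locked, or else it has a unique maximizing measure whose support $X$ is an infinite $\kappa$-balanced set. Consider the second case. By Proposition~\ref{prop:linear}, $q(t)\le K't$ for large $t$, where $K'$ depends only on $\kappa$ and $\lambda$.

Let $t=2\log(1/\delta)$. For small $\delta$, the $t$-cells have diameter less than $\delta$. The graph $G_{\kappa t}$ has at most $q(\kappa^2t)\le K'\kappa^2t$ vertices. So the path of any longer orbit segment contains a cycle. By balance, this cycle passes through every $t$-cell. This proves (i) with $K=3K'\kappa^2$.

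The phases $\pi_{t_j}$ are compatible. They define a continuous map from $X$ onto $\varprojlim\Z/q_j\Z$ that carries $T$ to the addition of $1$. Since $q_j\to\infty$, this proves (ii).
\end{proof}

\begin{rmk}
Infinite balanced sets do exist when $\kappa$ is large. In the full shift on two symbols, an example is the subshift of the substitution $a\mapsto aabb$, $b\mapsto abab$. The two images have the same first letter, the same last letter and the same letter counts, so their iterates contain each short word equally often. Theorem~\ref{thm:ratio} therefore cannot hold with an arbitrarily large constant in place of $r_0$. To exclude the second alternative of Theorem~\ref{thm:D} for all $r$, one has to use more about smooth functions than the size of a bump.
\end{rmk}

\end{document}
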